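# Rigorous weak-disorder asymptotics of the nodal density of states of a single Weyl cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of a single Weyl cone in a Gaussian random potential find a nonzero density of states at the node, while saddle-point calculations have produced both a vanishing and a finite fluctuation prefactor. Neither method controls the infinite system as the disorder strength $W$ tends to zero. We prove, for the same continuum model, that $\rho(0)=[A+o(1)]W^{-\alpha}|\ln W|^{\beta}e^{-S/W^2}$ with $A>0$ and $\alpha\ge4$, where $S$ is the least action of a potential that binds a zero mode. Fluctuations therefore enhance the rare-region contribution by at least $W^{-4}$. We have $\alpha=4$ exactly when the minimizing potentials are nondegenerate, and then $\beta=0$ and $A$ is given by an explicit Fredholm determinant. The proof accounts for all disorder configurations, including those with many rare regions.

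---

Instanton calculus is the standard tool for describing rare states in disordered systems [1]. In a spectral gap it rests on firm ground, because a rare state decays exponentially and hardly notices the rest of the sample. A band touching offers no such protection. Rare states there have power-law tails, and they hybridize both with one another and with a gapless continuum.

Three-dimensional Weyl semimetals are the central example. Perturbative methods predict a stable semimetal at weak disorder [2]. Nandkishore, Huse, and Sondhi argued that rare potential wells instead give an exponentially small density of states at the node [3], and lattice simulations agreed [4]. Buchhold, Diehl, and Altland then concluded that fluctuations about the instanton remove this contribution for a single cone [5]. Wilson, Huse, Das Sarma, and Pixley simulated the single cone directly and fitted a nonzero $\rho(0)$ to the form $ae^{-b/W^2}$ [6]. A study of dilute spherical impurities also found a nonzero value [7].

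The most precise result so far is due to Wilson [8] (see Ref. [9] for a review). A supersymmetric one-loop expansion about a numerically computed, spherically symmetric "hedgehog" instanton gives $\rho(0)\approx27.47\,W^{-4}e^{-6.4163/W^2}$. An expansion about one saddle does not, however, bound what the other configurations contribute. An infinite sample contains rare regions at positive density, as well as exponentially more numerous strong scatterers that just fail to bind a zero mode. Rigorous renormalization has been carried out for a hierarchical version of the problem [10].

In this work we determine the nodal density of states of the model of Ref. [6] with a relative error that provably vanishes as $W\to0$. We work in infinite volume, without a momentum cutoff and at arbitrarily fine energy resolution. The proof combines spectral averaging [11], correctors and concentration of measure as used in stochastic homogenization [12], and Laplace's method for Gaussian measures [13]. The technical steps are proved in the Supplement.

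*Continuum model*: With the velocity and the correlation length set to one,

$$H=D+V,\qquad D=-i\boldsymbol\sigma\cdot\nabla,\qquad \mathbb E\,V(x)V(z)=W^2C(x-z),\tag{1}$$

where $V$ is a centered Gaussian field and $C(x)=e^{-|x|^2}$. The proof uses only that $C=\gamma*\gamma$ for a positive, even Schwartz function $\gamma$ whose Fourier transform has no zeros. Since $V$ is smooth, $H$ is essentially self-adjoint [14] and its spectral projections $P_I$ onto bounded intervals have smooth kernels. The density of states averaged over an interval $I$ is

$$\rho_I=|I|^{-1}\,\mathbb E\operatorname{tr}P_I(0,0).\tag{2}$$

Potentials of finite action form the real Hilbert space $\mathcal H=\gamma*L^2$, with $\|\gamma*f\|=\|f\|_2$ and $\langle C*f,v\rangle=\int fv$. The action of $h$ is $\frac12\|h\|^2$.

Time reversal lets us combine a spinor and its Kramers partner into a $2\times2$ matrix in the real span of $1$ and $i\sigma_j$, that is, a quaternion. All wave functions below are quaternion valued, with $(f,f')=\int f^\dagger f'$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $T_xV=V(\cdot+x)$. Constants in $\lesssim$ are independent of $W$ and $I$.

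*Rare states*: Call $h\in\mathcal H$ resonant if $D+h$ has a square-integrable zero mode, and set

$$S=\inf\{\tfrac12\|h\|^2:h\text{ resonant}\},\qquad p=e^{-S/W^2}.\tag{3}$$

An instanton is a minimizer. No symmetry is assumed.

**Lemma 1.** We have $0<S<\infty$, and the set of instantons is nonempty and compact modulo translations. Each instanton $h$ binds exactly one Kramers doublet $\Psi_h$, and $|\Psi_h|\lesssim\langle x\rangle^{-2}$. With $\|\Psi_h\|_2=1$, there is a real $\lambda_h\ne0$ such that

$$h=\lambda_h\,C*|\Psi_h|^2.\tag{4}$$

Near $h$, the resonant potentials form an analytic hypersurface with tangent space $h^\perp$. The Hessian of the action on it is $1+B_h\ge0$, where $B_h$ is trace class and

$$\langle v,B_hv\rangle=2\lambda_h\big(v\Psi_h,(D+h)^{-1}v\Psi_h\big),\qquad v\in h^\perp.\tag{5}$$

Equation (4) is the instanton equation of Refs. [3,5,8]. For the hedgehog, the doublet statement appears in Ref. [8].

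The space $\mathcal N=\ker(1+B_h)$ has finite dimension $d$ and contains the three translation modes $\partial_jh$. We call $h$ nondegenerate if $d=3$. Let $F$ be the orthogonal complement of $\mathcal N$ in $h^\perp$, and let $\det'$ denote the determinant on $F$.

Take $u\propto C*\langle x\rangle^{-2}$, normalized by $\int u|\Psi_h|^2=1$. The hypersurface is a graph $h+v+\tau(v)u$ over small $v\in h^\perp$. For small $y\in\mathcal N$, minimize the action on this graph over $v\in y+F$. By the implicit function theorem, the minimizer $h_y$ and its action $\mathcal S(y)\ge S$ are analytic in $y$. Define

$$d\mu_h=\frac{e^{-\mathcal S(y)/W^2}\,dy}{(2\pi W^2)^{(d+1)/2}},\qquad c_h=\frac{2|\lambda_h|}{\sqrt{2S\det'(1+B_h)}}.\tag{6}$$

*Asymptotics of the density of states*: Our main result is the following.

**Theorem.** There are $A>0$, a rational $\alpha\ge4$, and an integer $\beta\ge0$ such that, as $W\to0$,

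$$\rho_I=[A+o(1)]\,W^{-\alpha}|\ln W|^\beta e^{-S/W^2},\tag{7}$$

uniformly over intervals $I\subset[-p^{4/5},p^{4/5}]$. If every instanton is nondegenerate, then there are finitely many modulo translations, $\alpha=4$, $\beta=0$, and

$$A=\sum_{h\ \mathrm{mod\ translations}}\frac{|\lambda_h|}{2\pi^2}\left[\frac{\det\langle\partial_ih,\partial_jh\rangle}{2S\det'(1+B_h)}\right]^{1/2}.\tag{8}$$

Otherwise $\alpha>4$.

Since $I$ may shrink to $\{0\}$ at fixed $W$, this includes the node itself.

The proof has three steps. First, we remove the regions whose local action is close to $S$ or larger. The remaining background still contains strong scatterers, but its zero-energy propagator decays almost like $1/r^2$ out to the exponentially large distance $L=p^{-3/4}$.

Second, we average over a collective shift of all the removed regions. Up to factors that are harmless on the exponential scale, their joint effect on a distant point is at most $p^{3/2}L^{1/2}$, and that of everything beyond $L$ is at most $L^{-3/2}$. Both equal $p^{9/8}\ll p$.

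Third, for an isolated region an exact sum rule fixes the spectral weight, whatever the rest of the sample does. The outcome is a finite-dimensional integral.

**Proposition 2.** For every instanton $h$ and every sufficiently small neighborhood $Y$ of $0$ in $\mathcal N$, we have $\mu_h(Y)\lesssim\rho_I$. Given $\varepsilon>0$, there are finitely many instantons $h_i$, such neighborhoods $Y_i$ (as small as we like), and continuous functionals $\vartheta_i\ge0$ for which

$$\Big|\rho_I-\sum_ic_{h_i}\int_{Y_i}\vartheta_i(h_{i,y})\,d\mu_{h_i}\Big|\le\varepsilon\rho_I\tag{9}$$

for all small $W$. The integrands are compactly supported in $Y_i$. Every instanton in the support of $\vartheta_i$ is one of the $h_{i,y}$, and $\sum_i\int\vartheta_i(T_xh)\,dx=1$ for every instanton $h$.

*Proof of the Theorem.* We use the following consequence of resolution of singularities [15]. For an analytic phase and a smooth amplitude supported close enough to a minimum, a Laplace integral has an asymptotic expansion in powers and bounded integer powers of logarithms. The exponents lie in finitely many rational arithmetic progressions that depend only on the phase.

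Let $f(W)=W^{-\alpha}|\ln W|^\beta p$ be the largest term that occurs for some $\mu_{h_i}$ and some amplitude. By positivity, each $\mu_{h_i}/f$ converges against continuous compactly supported functions, and one of the limits is nonzero. Proposition 2 gives $\liminf\rho_I/f>0$. It also shows that the upper and lower limits of $\rho_I/f$ are finite and differ by a factor of at most $(1+\varepsilon)/(1-\varepsilon)$. Hence $f$ does not depend on $\varepsilon$, and Eq. (7) follows.

The translates of $h$ form a three-dimensional submanifold of $Y$ on which $\mathcal S=S$. Each translate has a Hessian kernel of the same dimension $d$, so the Hessian of $\mathcal S$ vanishes along this submanifold. Thus $\mathcal S-S$ is at most cubic in the distance from it, and

$$\rho_I\gtrsim\mu_h(Y)\gtrsim W^{-4-(d-3)/3}p .$$

This gives $\alpha\ge4$, with strict inequality if some $d>3$.

If $d=3$ for every instanton, the translates fill $Y$. The translation orbits are then isolated, and finite in number by compactness. Moreover $\mathcal S\equiv S$, and $dy/dx\to(\det\langle\partial_ih,\partial_jh\rangle)^{1/2}$ as $Y$ shrinks. Equation (9) now yields Eq. (8). ∎

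*Discussion*: The theorem rules out the vanishing prefactor of Ref. [5]. It also shows that the constant prefactor fitted in Ref. [6] cannot be asymptotically correct, since $\rho(0)e^{S/W^2}$ diverges at least as fast as $W^{-4}$. The weight is very unevenly distributed. By Eq. (S13) below and Markov's inequality, the local density of states at a given point is smaller than $p^{1/200}\rho_I$ with probability tending to one.

We have not proved that the hedgehog of Ref. [8] is the global minimizer, or that it is nondegenerate, although the numerics there support nondegeneracy. The identification of $S$, $\alpha$, and $A$ with the values reported there is thus reduced to a deterministic variational problem. Equation (7) holds whatever its answer.

There is little room for a competing minimizer. Frank and Loss showed that $\|h\|_3^2\ge9(\pi/2)^{4/3}$ for every resonant $h$ [16]. By Lieb's theorem the $L^2\to L^3$ norm of a Gaussian convolution can be computed on Gaussians [17], which gives $\|h\|^2\ge4\|h\|_3^2/(\sqrt3\pi)$ for $C=e^{-|x|^2}$. Hence $S>6.04$, within 6% of the hedgehog value $6.4163$. Finally, our result is asymptotic in $W$ and makes no statement at the disorder strength of the avoided transition.

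---

# Supplement to "Rigorous weak-disorder asymptotics of the nodal density of states of a single Weyl cone"

Section S1 collects the averaging estimates, and Sec. S2 proves Lemma 1. Sections S3–S5 carry out the three steps that prove Proposition 2.

Fix a small absolute constant $\delta>0$. We write $a\preceq b$ if $a\le p^{-O(\delta)}b$ for small $W$, with an absolute constant in the exponent. Three lengths are used:

$$L_0=p^{-1/100},\qquad L_1=p^{-1/10},\qquad L=p^{-3/4}.$$

Let $X=L^2\cap L^\infty$, and let $Q_j$ be the unit cube centered at $j\in\mathbb Z^3$. The field $V$ lies almost surely in the weighted Sobolev space $\mathcal W=H^2(\langle x\rangle^{-4}dx)$, in which closed balls of $\mathcal H$ are compact.

The kernel of $D^{-1}$ is $K=i\boldsymbol\sigma\cdot x/4\pi|x|^3$. Let $\phi_\ell$ be a smooth radial probability density scaled to have support in $|x|\le\ell$, and put $k_\ell=K-\phi_\ell*K$ and $k_\infty=K$. By Newton's theorem, $k_\ell$ is supported in $|x|\le\ell$ and $|k_\ell|\le|K|$. As convolution operators, $Dk_\ell=1-\phi_\ell$.

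We use three standard Gaussian facts [18].

- A function of $V$ that is $\Lambda$-Lipschitz under shifts in $\mathcal H$ deviates from its mean by more than $a$ with probability at most $2e^{-a^2/2\Lambda^2W^2}$.
- For closed $\mathcal E\subset\mathcal W$, $\limsup W^2\ln\mathbb P(V\in\mathcal E)\le-\inf_{\mathcal E}\frac12\|h\|^2$.
- If a Gaussian polynomial of degree at most two tends to zero in $L^1$, every exponential moment of its modulus tends to one.

## S1. Spectral averaging

Let $m(f)=(f,P_If)/|I|$, defined for $f\in L^2$ and for compactly supported distributions. It is a real scalar, $m^{1/2}$ is a seminorm, and $m(fq)=|q|^2m(f)$ for a constant quaternion $q$. The local density of states is $\nu(x)=m(\delta_x)$, so $\rho_I=2\,\mathbb E\nu(x)$. The restriction on $I$ and Minkowski's inequality give

$$m(Hf)\le p^{8/5}m(f),\qquad \mathbb E\,m(f)\le\|\bar f\|_1^2\,\rho_I\quad\text{if }|f|\le\bar f\text{ with }\bar f\text{ nonrandom}.\tag{S1}$$

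For bounded $u>0$ we have the sum rule [11]

$$\int_{\mathbb R}m_{V+tu}(f)\,dt=\|u^{-1/2}f\|_2^2.\tag{S2}$$

To see this, take a spinor $f=u^{1/2}\varphi$ and $\operatorname{Im}z>0$, and let $M=u^{1/2}(H-z)^{-1}u^{1/2}$. Then $(f,(H+tu-z)^{-1}f)=(\varphi,M(1+tM)^{-1}\varphi)$ is analytic with positive imaginary part for $\operatorname{Im}t\le0$. Since $\operatorname{Im}M>0$, it behaves as $\|\varphi\|_2^2/t$ when $t\to-i\infty$. Its imaginary part therefore integrates over real $t$ to $\pi\|\varphi\|_2^2$ for every $z$, which is Eq. (S2).

If $r_t$ is Lipschitz on an interval $J$ of length at most one, we write it as the integral of its derivative and use Minkowski's inequality to get

$$\int_Jm_{V+tu}(r_t)\,dt\lesssim b,\qquad b=\sup_{t\in J}\big(\|u^{-1/2}r_t\|_2^2+\|u^{-1/2}\partial_tr_t\|_2^2\big).\tag{S3}$$

Now split $V=V_1+V_2$ into independent fields of strengths $(W^2-W^4)^{1/2}$ and $W^2$. For an event $\mathcal E$, let $\mathcal E^+$ be its enlargement by shifts of $V_2$ of $\mathcal H$-norm at most $2W^2$. Let $u>0$ be a unit vector of $\mathcal H$, which may depend on $V_1$. Then

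$$\mathbb E[1_{\mathcal E}\,m(r)]\lesssim W^{-2}\,\mathbb E[1_{\mathcal E^+}b],\tag{S4}$$

where $b$ bounds the norms in Eq. (S3) at all points of $\mathcal E^+$ within $2W^2$ of the configuration.

Indeed, condition on everything except the component $t$ of $V_2$ along $u$, and cut the $t$ axis into intervals of length $W^2$. Apply Eq. (S3) to each interval that meets $\mathcal E$. The Gaussian density there is at most a constant times $W^{-2}$ times the probability of the adjacent interval toward the origin.

Finally, $f=\phi_1f-Vk_1f+Hk_1f$. Applying this twice to $\delta_x$ and using Eq. (S1) bounds $\nu(x)$ by finitely many terms $m(r)$. Each $r$ lies in $L^2$, is supported within distance 2 of $x$, and is at most quadratic in $V$. Equation (S4) and Hölder's inequality give

$$\mathbb E[1_{\mathcal E}\,\nu(x)]\lesssim W^{-2}\,\mathbb P(\mathcal E^+)^{1-\delta}.\tag{S5}$$

In particular $\rho_I$ is finite.

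## S2. Zero modes and instantons

### A. Existence and compactness

Put $\Gamma_a(x)=|x|^{-2}\langle x\rangle^a$ for $a=0$ or $\delta$. Separating the singularities and applying Cauchy–Schwarz to the rest gives, on $\mathbb R^3$ or on a large torus,

$$\int\Gamma_a(x-x')\,|v(x')|\,\Gamma_a(x'-z)\,dx'\lesssim\|v\|_X\,\Gamma_a(x-z).\tag{S6}$$

Likewise, $Kv$ has norm $\lesssim\|v\|_X$ on $L^\infty$ and on $\langle x\rangle^{-2}L^\infty$.

An $L^2$ zero mode is bounded by elliptic regularity, and it solves $f=-Khf$. Conversely, let $f$ be a bounded solution of this equation. Split $h=h'+h''$, with $h'$ compactly supported and $h''$ small in $X$. Then $f=-(1+Kh'')^{-1}Kh'f=O(\langle x\rangle^{-2})$.

Small potentials are not resonant, so $S>0$. The operator $C^{1/2}KC^{1/2}$, with $C$ acting by multiplication, is compact, self-adjoint, and nonzero. Hence a multiple of $C$ is resonant, and $S<\infty$.

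**Lemma 3.** Let $\ell_n\to\infty$, with $\ell_n=\infty$ allowed, and let $v_n$ be uniformly bounded in $X$ on all balls of radius $\ell_n$. Suppose $\|f_n\|_\infty=1$, $|f_n(0)|\ge\frac12$, and $\|(1+k_{\ell_n}v_n)f_n\|_\infty\to0$. If $v_n\to h\in\mathcal H$ locally uniformly, then $h$ is resonant.

*Proof.* Distances beyond $r$ contribute $O(r^{-1/2})$ to $k_{\ell_n}v_nf_n$, by Cauchy–Schwarz. The rest is equicontinuous. A subsequence of $f_n$ therefore converges locally uniformly to a nonzero bounded solution of $f=-Khf$. ∎

Translate a minimizing sequence for Eq. (3) so that its zero modes peak at the origin. A weak limit is resonant by Lemma 3, so the norms converge and the convergence is strong. This proves existence and compactness.

### B. Finite-rank regularization

Let $\Psi_1,\dots,\Psi_k$ be a quaternionic basis of zero modes of $D+h$, with $(\Psi_a,u\Psi_b)=\delta_{ab}$. Here $u\propto C*\langle x\rangle^{-2}$ is comparable to $\langle x\rangle^{-2}$. Set $g_a=u\Psi_a$ and $gg^\dagger=\sum_ag_a(g_a,\cdot)$. The operator $D+h+gg^\dagger$ has no $L^2$ zero mode $f$: pairing with $\Psi_a$ gives $(g_a,f)=0$, so $f$ is a combination of the $\Psi_a$ and vanishes.

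We need one perturbation rule. Let $R$ be an inverse of a Weyl operator with bounded potential, with kernel $O(\Gamma_a)$. Let $P=U+gg^\dagger$, with $U$ bounded and supported in a fixed ball. Then $RP$ is compact on bounded continuous functions and maps them into $\langle x\rangle^{a-2}L^\infty$. If $1+RP$ is bounded below there, it is invertible, and

$$R'=(1+RP)^{-1}R=\sum_{i=0}^3(-RP)^iR+RP(1+RP)^{-1}(RP)^3R\tag{S7}$$

has kernel $O(\Gamma_a)$. This follows from Eq. (S6), because $(RP)^3R(x,z)$ is nonsingular and $O(\langle z\rangle^{a-2})$.

Taking $R=(1+Kh'')^{-1}K$ and $U=h'$ shows that $G=(D+h+gg^\dagger)^{-1}$ has kernel $O(\Gamma_0)$. By Eq. (S6), the corresponding inverse $G_v$ for $h+v$ is analytic in small $v\in X$ and obeys the same bound. The potential $h+v$ is resonant exactly when the Hermitian matrix $e(v)=1-g^\dagger G_vg$ is singular. Since $Gg_a=\Psi_a$,

$$e_{ab}(v)=(\Psi_a,v\Psi_b)-(v\Psi_a,Gv\Psi_b)+O(\|v\|^3).\tag{S8}$$

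### C. The doublet and the Hessian

Let $h$ be an instanton. On the convex set of small $v$ with $\|h+v\|<\|h\|$, the matrix $e(v)$ is invertible, so its signature is constant. For suitable $x$, one of the directions $\pm C(\cdot-x)$ points into this set, and along it the linear term of Eq. (S8) is definite. Hence $e$ is definite on the whole set.

The linear term is therefore semidefinite, with one sign, on the half-space $\langle v,h\rangle<0$. It must vanish on $h^\perp$. Thus $C*|\Psi|^2$ is a multiple of $h$ for every zero mode $\Psi$, and all zero modes have proportional densities. If $k\ge2$, then at any given point some nonzero combination of them vanishes, so they would all vanish everywhere. Hence $k=1$, and Eq. (4) holds.

By Eq. (S8), the resonant set is an analytic graph with $\tau(v)=(v\Psi_h,Gv\Psi_h)+O(\|v\|^3)$. For $v\perp h$ we have $(D+h)Gv\Psi_h=v\Psi_h$. Since $\langle h,u\rangle=\lambda_h$, Eq. (5) follows.

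The Hardy–Littlewood–Sobolev inequality gives $G:L^{3/2}\to L^3$. The identity $G=K-KPK+KPGPK$, with $P=h+gg^\dagger$, then shows that $|D|^{1/2}G|D|^{1/2}$ is bounded. The map $v\mapsto|D|^{-1/2}v\Psi_h$ is Hilbert–Schmidt on $\mathcal H$, because

$$\iint C(x-z)\,|x-z|^{-2}\,|\Psi_h(x)||\Psi_h(z)|\,dx\,dz<\infty.$$

So $B_h$ is trace class, and Lemma 1 is proved.

By Eqs. (4), (5), and (S6), $h$ and the elements of $\mathcal N$ have the form $C*f$ with $|f|\lesssim\langle x\rangle^{-4}$. Pairing with them is therefore continuous on $\mathcal W$.

## S3. The background

### A. Local action

Let $s=(1-\delta)S$. We choose $\kappa$ small, then $\ell$ large, then $\ell_1$ large, all independent of $W$. Define

$$\|v\|_x^2=\sum_{|a|\le2}\int e^{-\kappa|x-z|/\ell}|\partial^av(z)|^2dz,\qquad n_x(v)^2=\inf_{h\in\mathcal H}\Big[\frac{\|h\|^2}{2s}+\frac{\|v-h\|_x^2}{\kappa^2}\Big].$$

Each $n_x$ is a continuous seminorm on $\mathcal W$, and $n_x\le e^{\kappa|x-z|/2\ell}n_z$. For $h\in\mathcal H$ and $|x-z|>\ell_1$,

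$$n_x(h)^2\le\frac{\|h\|^2}{2s},\qquad n_x(h)^2+n_z(h)^2\le(1+\delta)\frac{\|h\|^2}{2s}.\tag{S9}$$

For the second bound, write $h=\gamma*f$ and split $f$ along the plane midway between $x$ and $z$. Since $\mathbb E\,n_x(V)=O(W)$, concentration gives, for fixed $0<a\le1$ and such $x,z$,

$$\mathbb P(n_x>a)\preceq p^{a^2},\qquad\mathbb P(n_x>a,\ n_z>a)\preceq p^{2a^2}.\tag{S10}$$

These bounds hold for both $V$ and $V_1$.

As $\kappa\to0$, the minimizer defining $n_0(h)$ converges weakly to $h$. By lower semicontinuity and Lemma 1, we may take $\kappa$ so small that every instanton has $n_j>1$ at some lattice site.

**Proposition 4.** There is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le p^3$ and the following property. To each $V$ within $\mathcal H$-distance $\sqrt{2S}+2$ of $\mathcal G$ belong a potential $V^\circ$ and a Hermitian operator $R$ on the torus of side $L$, such that:

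1. $(D+V^\circ)Rf=f+c$ with a constant $|c|\lesssim L^{-3}\|f\|_1$, and $R$ has kernel $O(\Gamma_\delta)$.
2. On $|x|\le L/4$ both $V$ and $V^\circ$ are $O(1)$, and they coincide on every cube $Q_j$ with $n_j(V)\le1-\delta$.
3. The map $V\mapsto V^\circ\in X$ is Lipschitz under shifts in $\mathcal H$. Derivatives of $R$ and $c$ along unit shifts obey the bounds in (1).

In the proof, which occupies the rest of this section, constants are independent of $\ell$ unless stated otherwise.

### B. Truncation and short distances

Write $V=W\gamma*\zeta$ with $\zeta$ white noise. Let $\tilde V$ be obtained by repeating $\zeta$ periodically from the central cube of side $L$, and set

$$v(x)=\tilde V(x)\big/\max\{1,n_x(\tilde V)\}.$$

The denominator varies by a factor $1+O(\kappa)$ on a ball of radius $\ell$. On each such ball, $v$ is therefore within $O(\kappa)$ in $X$ of a potential of action at most $s$. The same holds for $tv$ with $0\le t\le1$, and what follows applies to these potentials too.

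Under a variation $w$ of $\tilde V$, the variation of $v(x)$ is at most $|w(x)|+|v(x)|\,\|w\|_x/\kappa$. Also $\int e^{-\kappa|x-z|/\ell}v(x)^2dx\lesssim\kappa^{-3}$. Hence $V\mapsto v\in X$ is Lipschitz, uniformly in $\ell$.

No potential of action at most $s$ is resonant. By Lemma 3, $1+k_\ell v$ is thus uniformly bounded below in the supremum norm once $\kappa$ is small and $\ell$ is large. By continuity in $t$ it has a bounded inverse $\Pi$. Conjugation with a weight $e^{c|x-x_0|/\ell}$ changes $k_\ell v$ by $O(c)$, as in Ref. [19]. For small $c>0$ it follows that

$$|\Pi f(x)|\lesssim\sup_ze^{-c|x-z|/\ell}|f(z)|.$$

The substitution $\psi=\Pi(\bar\psi+k_\ell f)$ turns $(D+v)\psi=f+\mathrm{const}$ into

$$(D+\mathcal V)\bar\psi=\phi_\ell f-\mathcal Vk_\ell f+\mathrm{const},\qquad\mathcal V=\phi_\ell v\Pi,\tag{S11}$$

with $\bar\psi=\phi_\ell\psi$ for solutions. The $L^1$ norm of $v$ on a ball of radius $\ell$ is $O(\ell^{3/2})$. In units where $\ell$ is the unit of length, the effective potential is therefore weak:

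$$|\mathcal Vf(x)|\lesssim\ell^{-1/2}\sup_ze^{-c|x-z|}|f(z)|.$$

### C. A small corrector implies decay

Let $R$ be the inverse of $D+v$ compressed to functions of zero spatial mean, when it exists, and let $R$ vanish on constants. The corrector $\Phi=1-Rv$ has mean one and satisfies

$$(D+v)\Phi=E,\qquad(D+v)Rf=f-\operatorname{mean}(\Phi^\dagger f),$$

with $E$ a real constant. Put $\bar\Phi=\phi_\ell\Phi$, so that $\Phi=\Pi\bar\Phi$ and $(D+\mathcal V)\bar\Phi=E$. For a small $\varepsilon_0$ depending only on $\delta$, define

$$Z(v)=\min\big\{\varepsilon_0,\ \max(\|\bar\Phi-1\|_\infty,\,L|E|)\big\},$$

with $Z=\varepsilon_0$ if $R$ does not exist.

Suppose $Z<\varepsilon_0$, so that $\|\Phi\|_\infty\lesssim1$. Use $\ell$ as the unit of length, and put $\|F\|_*=\|\langle x\rangle^{9/4-\delta}F\|_4$. Let $q$ be the mean-zero solution of $Dq=F-\operatorname{mean}F$. Hölder's inequality gives $|q|\lesssim\langle x\rangle^{\delta-2}\|F\|_*$, and hence $\|Eq\|_*\lesssim\varepsilon_0\|F\|_*$.

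Calderón–Zygmund operators are bounded on $L^4$ with an $A_4$ weight [20], and $\langle x\rangle^{9-4\delta}$ is such a weight. So $\|\nabla q\|_*\lesssim\|F\|_*$, uniformly in the size of the torus. Now

$$(D+\mathcal V)(\bar\Phi q)=Dq+Eq-i\sigma_j(\bar\Phi-1)\partial_jq+\big[\mathcal V(\bar\Phi q)-(\mathcal V\bar\Phi)q\big].\tag{S12}$$

The bracket involves only differences $q(z)-q(x)$. By Morrey's inequality it is pointwise $\lesssim\ell^{-1/2}(\int e^{-c|x-z|}|\nabla q(z)|^4dz)^{1/4}$. The last three terms of Eq. (S12) thus have total norm $\lesssim(\varepsilon_0+\ell^{-1/2})\|F\|_*$, which we make less than $\frac12\|F\|_*$.

A Neumann series now solves Eq. (S11). For $|f|\le1$ supported in $|x|\le5$, it gives $|\psi|\lesssim\langle x\rangle^{\delta-2}$. The function $Rf=\psi-\Phi\operatorname{mean}\psi$ obeys the same bound. In the original units this implies

$$\|R\,\phi_\ell(\cdot-x)\|_2\lesssim\ell^{-1/2}.$$

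For a point source, the function $k_\ell\sum_{i\le3}(-vk_\ell)^i\delta_z$ solves the equation up to a bounded error supported within $4\ell$ of $z$. Hence $R$ has kernel $O(\Gamma_\delta)$, with a constant depending on $\ell$.

### D. The corrector is small

Under a variation $w$ of $v$, $\Phi$ changes by $-Rw\Phi$ and $E$ by $\operatorname{mean}(\Phi^\dagger w\Phi)$. On $\{Z<\varepsilon_0\}$, both $\bar\Phi(x)$ and $LE$ therefore have $L^2$ gradients $O(\ell^{-1/2})$. The uniform bound on $R$ shows that $R$ still exists at the boundary of this set, so $Z$ is continuous. Consequently $Z$ is globally $O(\ell^{-1/2})$-Lipschitz under shifts in $\mathcal H$.

Let $\theta$ be a Lipschitz function equal to one on $[0,\varepsilon_0/2]$ and zero at $\varepsilon_0$. The variables

$$\theta(Z)\,(\bar\Phi(x)-1),\qquad\theta(Z)\,LE$$

are also globally $O(\ell^{-1/2})$-Lipschitz, and both have expectation zero. The first is stationary with zero spatial mean. The second is odd under $\tilde V(x)\mapsto-\tilde V(-x)$, which preserves $Z$ and the law of $\tilde V$.

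Apply concentration at $O(L^3)$ points $x$, which suffices because $\nabla\bar\Phi$ is bounded. For each $t\in[0,1]$ this gives

$$\mathbb P\big(\varepsilon_0/8<Z(tv)\le\varepsilon_0/2\big)\lesssim L^3e^{-c\ell/W^2}.$$

The function $t\mapsto Z(tv)$ starts at zero and is $O(L^{3/2})$-Lipschitz. It cannot cross this range unnoticed by a grid of $L^2$ values of $t$. For large $\ell$, we conclude that $Z(v)\le\varepsilon_0/8$ with probability at least $1-p^4$.

Let $\mathcal G$ be the event that this holds, that $|V|$ is below a large constant on $|x|\le L$, and that $\|V-\tilde V\|_x\le L^{-3}$ for $|x|\le L/3$. The last two conditions fail with probability at most $p^4$, by Gaussian tail bounds and the decay of $\gamma$. Shifts of norm at most $\sqrt{2S}+2$ keep $Z<\varepsilon_0$ and preserve the other two bounds up to constants.

Set $V^\circ=v+\chi(V-\tilde V)$, where the cutoff $\chi$ equals one on $|x|\le L/4$ and vanishes beyond $L/3$. The added term is $o(1)$ in $X$, so Eq. (S6) preserves the bounds on $R$ and $\Phi$. This gives (1). If $n_j(V)\le1-\delta$, then $n_x(\tilde V)\le1$ on $Q_j$, which gives (2). Statement (3) follows from $\partial R=-R(\partial V^\circ)R$, the formula for the variation of $\Phi$, and Eq. (S6). ∎

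We call $V$ *good* if it lies within $\sqrt{2S}+1$ of $\mathcal G$.

## S4. Reduction to one rare region

### A. Far from rare regions

Let $\mathcal F$ be the event that $n_j(V)<1-4\delta$ for all $|j|\le L_0$. We claim that, for $x\in Q_0$,

$$\mathbb E[1_{\mathcal F}\,\nu(x)]\preceq p/L_0+p^{9/8}+p^{1/10}\rho_I.\tag{S13}$$

By Eq. (S5), we may restrict to the event $\mathcal E\subset\mathcal F$ on which $V$ is good and $n_j(V_2)\le\delta$ for $|j|\le L$. Let $w=R\delta_x$, and let $\chi$ cut off smoothly between radii $L/10$ and $L/5$. Then

$$\delta_x=H(\chi w)+r,\qquad r=-\chi(V-V^\circ)w-(D\chi)w-\chi c.$$

By Eq. (S1), the first term contributes $\preceq p^{8/5}L^2\rho_I=p^{1/10}\rho_I$.

On $\mathcal E^+$, a cube where $V\ne V^\circ$ has $|j|>L_0$ and $n_j(V_1)>1-3\delta$. So on $Q_j$ both $r$ and its derivatives along unit shifts are $\preceq b_j$, where

$$b_j=|j|^{-2}\,1\{|j|>L_0,\ n_j(V_1)>1-3\delta\}+L^{-3},\qquad|j|\le L.$$

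These numbers depend only on $V_1$. We may therefore use Eq. (S4) with the collective direction $u\propto\sum_jb_j^{2/3}C(\cdot-j)$, whose norm before normalization is $\lesssim(\sum b_j^{4/3})^{1/2}$. This gives $b\preceq(\sum_jb_j^{4/3})^{3/2}$.

Let $N_a$ count the sites with $a<|j|\le2a$ and $n_j(V_1)>1-3\delta$. Equation (S10) gives $\mathbb EN_a\preceq pa^3$ and $\mathbb EN_a^2\preceq pa^3+p^2a^6$. By Cauchy–Schwarz, $\mathbb EN_a^{3/2}\preceq pa^3+(pa^3)^{3/2}$. Summing over the $O(W^{-2})$ dyadic shells,

$$\mathbb Eb\preceq\sum_aa^{-4}\,\mathbb EN_a^{3/2}+L^{-3/2}\preceq p/L_0+p^{3/2}L^{1/2}+L^{-3/2},$$

which proves Eq. (S13).

### B. Centering a rare region

Call $j$ *marked* if $n_j(V)>1-5\delta$, and define

$$a_j=\min\{1,(n_j-1+5\delta)_+/\delta\},\qquad\Theta(V)=\frac{a_0}{\max\{1,\sum_{|j|\le\ell_1}a_j\}}.$$

The functional $\Theta$ is continuous on $\mathcal W$. For an instanton, some $a_j$ equals one, and by Eq. (S9) all marked sites lie within $\ell_1$ of one another. Hence $\sum_j\Theta(T_jh)=1$, and so $\int\Theta(T_xh)\,dx=1$.

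Suppose no two marked sites in $|j|\le3L_0$ are more than $\ell_1$ apart. Then $\sum_{|j|\le2L_0}\Theta(T_jV)$ lies in $[0,1]$ and equals one outside $\mathcal F$. The opposite event has probability $\preceq p^2L_0^6$ and is negligible by Eq. (S5). We may therefore insert this sum into $\mathbb E\int_{Q_0}\nu$ and use stationarity to move each term to the origin.

Let $\mathcal I$ be the event that $V$ is good and has no marked site with $\ell_1<|j|\le3L_1$. The probability that the origin is marked and $\mathcal I$ fails is $\preceq p^2L_1^3$, which is again negligible. With $\Omega=\bigcup_{|j|\le2L_0}Q_j$, we obtain

$$\rho_I=2\,\mathbb E\Big[\Theta\,1_{\mathcal I}\int_\Omega\nu\Big]+o(p+\rho_I).\tag{S14}$$

### C. The local zero mode

Fix $h$ in the $\mathcal W$-compact set $\mathcal K=\{\frac12\|h\|^2\le2S,\ n_0(h)\ge1-5\delta\}$. Take $u$ and $g$ as in Sec. S2 B, with $g$ absent if $h$ is not resonant. Consider $V$ that is close to $h$ in $\mathcal W$ and within $\mathcal H$-distance $\delta\sqrt{2s}$ of $\mathcal I$.

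On $|x|\le2L_1$ we have $V=V^\circ+U$, with $U$ bounded and supported in $|x|\le\ell_1+1$. Let $P=U+gg^\dagger$, with $g$ restricted to the central cube. For $V$ close enough to $h$ and $W$ small, $1+RP$ is uniformly bounded below.

To see this, suppose $V_n\to h$, $W_n\to0$, $\|f_n\|_\infty=1$, and $(1+R_nP_n)f_n\to0$. The functions $-R_nP_nf_n$ have supremum tending to one, are $O(\langle x\rangle^{\delta-2})$, and are locally equicontinuous by elliptic regularity. A limit would be a nonzero $L^2$ zero mode of $D+h+gg^\dagger$, which is impossible.

Equation (S7) thus defines $R'$, with kernel $O(\Gamma_\delta)$. Put $\Psi=R'g$ and $e=1-g^\dagger\Psi$. From now on $\chi$ cuts off between radii $L_1$ and $2L_1$. The same compactness argument identifies the limit of $\Psi$ as the basis $\Psi_h$ of zero modes:

$$\sup_x\langle x\rangle^{7/4}|\chi\Psi-\Psi_h|\le\omega.\tag{S15}$$

Here and below, $\omega$ stands for quantities that become arbitrarily small when we shrink first the neighborhood of $h$ and then $W$.

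On $|x|\le2L_1$ we have $H\Psi=ge+c$ with $c=O(L^{-3})$. For $x\in\Omega$,

$$\delta_x=g\Psi(x)^\dagger+H(\chi R'\delta_x)+r_x,\qquad ge=H(\chi\Psi)+r.\tag{S16}$$

Each remainder consists of a term containing $D\chi$, a term $\chi c$, and a bounded multiple of $(1-\chi)g$. Since $1/u\lesssim\langle x\rangle^2$, they satisfy $b\preceq1/L_1$.

By Eqs. (S4) and (S10), the $r_x$ contribute $\preceq pL_0^3/L_1=p^{1.07}$ to Eq. (S14). The terms containing $H$ contribute $o(\rho_I)$ by Eq. (S1). By the triangle inequality for $m^{1/2}$, we may replace $\nu(x)$ by $m(g\Psi(x)^\dagger)$.

This vanishes if $h$ is not resonant. If $h$ is resonant with action above $S$, choose a neighborhood on which the action stays bounded away from $S$. Since $\int_\Omega|\Psi|^2\lesssim1$, Eq. (S4) and the large deviation bound make its contribution $o(p)$. If $h$ is an instanton, then $\int_\Omega|\Psi|^2=1+O(\omega)$.

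Cover $\mathcal K$ by finitely many such neighborhoods, and take a subordinate continuous partition of unity near $\mathcal K$. The remaining configurations with $\Theta>0$ have probability $\preceq p^2$ and are negligible by Eq. (S5). Let the $\vartheta_i$ be $\Theta$ times the members of the partition centered at instantons. We choose the other neighborhoods to contain no instanton, so the $\vartheta_i$ have the normalization in Proposition 2. We have shown that

$$\rho_I=[2+O(\omega)]\sum_i\mathbb E[\vartheta_i1_{\mathcal I}\,m(g_i)]+o(p+\rho_I).\tag{S17}$$

The second identity in Eq. (S16) shows in the same way that configurations with $|e|>W^3$ contribute only $o(p+\rho_I)$.

## S5. Fluctuations about an instanton

### A. Coordinates

Fix an instanton $h\in\mathcal K$; every instanton has a translate there. Now $g=u\Psi_h$ and $\|u^{-1/2}g\|_2=1$. By the last remark of Sec. S2, a $\mathcal W$-neighborhood of $h$ is parametrized by

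$$V=h_y+tu+W\eta,\qquad|y|<y_0,\quad|t|<t_0,\quad\|W\eta\|_{\mathcal W}<t_0,$$

with $\eta$ in the closure of $F$. We take $y_0\ll t_0\ll1$. Instantons in this neighborhood are also close to $h$ in $\mathcal H$, since their norms agree, so they are among the $h_y$.

The projection of $u$ on $h$ has length $|\lambda_h|/\sqrt{2S}$. By the Cameron–Martin formula, the law of $V$ in these coordinates is

$$\frac{|\lambda_h|}{\sqrt{2S}}\exp\Big[-\frac{\|h_y+tu\|^2}{2W^2}-\frac{\langle h_y+tu,\eta\rangle}{W}\Big]\frac{dy\,dt\,\mathbb P(d\eta)}{(2\pi W^2)^{(d+1)/2}},\tag{S18}$$

where $\eta$ is standard Gaussian on $F$. For fixed $y$ and $\eta$, define the resonance window

$$J=\{|t|<t_0:\ V\in\mathcal I,\ |e|\le W^3\}.$$

We show that the Gaussian weight is nearly constant on $J$, and that $J$ exhausts the sum rule (S2).

### B. The weight on the window

Let $G_y=(D+h_y+gg^\dagger)^{-1}$, so that $\Psi_y=G_yg$ is the zero mode of $h_y$. Define

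$$t_1=-\frac{\int\eta|\Psi_y|^2}{\int u|\Psi_y|^2},\qquad v=\eta+t_1u,\qquad\Xi=-G_y(v\Psi_y).$$

Since $\int v|\Psi_y|^2=0$, we have $(D+h_y)\Xi=-v\Psi_y$. The direction $v$ is tangent to the set on which $h_y$ minimizes the action, so $\langle h_y,v\rangle=0$. By Eq. (4), $t_1$ vanishes at $y=0$, and its variance is $O(y_0^2)$.

Equation (S6) gives $\mathbb E|\Xi(x)|^2\lesssim\langle x\rangle^{-4}$. Hence the quadratic form

$$N^2=\int\big(\langle x\rangle^{-7/2}v^2+\langle x\rangle^{1/2}|\Xi|^2\big)\,dx+t_1^2+\langle u,\eta\rangle^2$$

has bounded expectation, uniformly in $y$.

Write $t=Wt_1+W^2t_2$ and $f=\Psi_y+W\Xi$. A direct computation gives the exact identity

$$Hf=W^2(v\Xi+t_2uf).$$

Pair $H(\chi f)$ with $\Psi$, and use $H\Psi=ge+c$. For $t\in J$, the term with $e$ is $O(W^3)(1+N)$, and those with $c$ and $D\chi$ are $O(1/L_1)(1+N)$. Therefore

$$t_2\int\chi\Psi^\dagger uf+\int\chi\Psi^\dagger v\Xi=O(W)(1+N).$$

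The first integral is $1+O(\omega)$, by Eq. (S15) and the bound

$$W\!\int\chi|\Psi|u|\Xi|\lesssim\int\langle x\rangle^{-4}|Wv|\lesssim t_0.$$

In the second, Eq. (S15) lets us replace $\chi\Psi$ by $\Psi_y$ at a cost $\omega N^2$. Thus

$$t_2=-\operatorname{Re}\int\Psi_y^\dagger v\Xi+O(\omega)(1+N^2).\tag{S19}$$

The terms of order $1/W$ in Eq. (S18) cancel because $\langle h_y,v\rangle=0$. The exponent is

$$-\frac{\mathcal S(y)}{W^2}-t_2\langle h_y,u\rangle-\tfrac12\|u\|^2(t_1+Wt_2)^2-(t_1+Wt_2)\langle u,\eta\rangle.$$

In our neighborhood $|W^2t_2|=|t-Wt_1|\lesssim t_0$, so Eq. (S19) gives $(Wt_2)^2\le\omega(1+N^2)$. As $y\to0$, the quadratic form $-\langle h_y,u\rangle\operatorname{Re}\int\Psi_y^\dagger v\Xi$ tends in $L^1$ to $\frac12\langle\eta,B_h\eta\rangle$, by Eq. (5) and the continuity of $G_y$. On $J$ the exponent is therefore

$$-\mathcal S(y)/W^2-\tfrac12\langle\eta,B_h\eta\rangle+\mathcal R.\tag{S20}$$

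Here $|\mathcal R|$ is bounded, independently of $t$, by a fixed number of moduli of Gaussian polynomials of degree at most two, each with $L^1$ norm at most $\omega$. Any fixed exponential moment of this bound is $1+\omega$.

### C. The spectral weight in the window

Equation (S2) gives $\int_Jm(g)\,dt\le1$. We claim that the integral is at least $1-\omega$ with probability tending to one, uniformly in $y$.

First, with probability tending to one the whole segment $|t|<t_0$ lies in $\mathcal I$. Add to $\eta$ an independent standard Gaussian vector $z\in F^\perp$. Then $W(\eta+z)$ is a copy of the original field. With high probability it lies in $\mathcal G$ and has $n_j\le\frac23$ for all $|j|\le3L_1$, since $L_1^3p^{4/9}$ is a positive power of $p$. The segment differs from it by $h_y+tu-Wz$. This shift has norm at most $\sqrt{2S}+1$, and by Eq. (S9) it has $n_j=O(\sqrt\delta)$ for $|j|>\ell_1$.

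Second, where $|e|>W^3$ on this segment, Eq. (S16) gives

$$m(g)\le2W^{-6}\big[p^{8/5}m(\chi\Psi)+m(r)\big].$$

By Eq. (S3), this integrates to $\preceq p^{8/5}L_1+1/L_1$, which tends to zero.

Third, let $|t|\ge t_0$, and let $\chi'$ cut off at radius $1/W$. Then

$$g=(1-\chi')g+t^{-1}\big[H(\chi'\Psi_h)-(D\chi')\Psi_h-\chi'(h_y-h+W\eta)\Psi_h\big].$$

Applying Eqs. (S1) and (S2) term by term gives

$$\int_{|t|\ge t_0}m(g)\,dt\lesssim t_0^{-2}\Big[W+y_0^2+W^2\!\int\chi'^2\eta^2\langle x\rangle^{-2}dx\Big].$$

The last term has expectation $O(W)$, and $y_0\ll t_0$. Since the integral over all $t$ equals one, the claim follows.

### D. Conclusion

Because $1+B_h$ is strictly positive on $F$, the variable $e^{-\langle\eta,B_h\eta\rangle/2}$ has a finite moment of some order greater than one. Its mean is $\det'(1+B_h)^{-1/2}$. On $J$ we have $|t|\lesssim W(1+N^2)$. For continuous $\vartheta$ it follows that $\vartheta(V)-\vartheta(h_y)\to0$ in probability, uniformly in $t\in J$ and $y$.

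Combine Eqs. (S18) and (S20) with Sec. S5 C and Hölder's inequality. For $\vartheta=1$ or $\vartheta=\vartheta_i$, with the expectation restricted to our neighborhood,

$$2\,\mathbb E\big[\vartheta\,1_{\mathcal I}\,1_{|e|\le W^3}\,m(g)\big]=c_h\int_{|y|<y_0}\big\{[1+O(\omega)]\,\vartheta(h_y)+o(1)\big\}\,d\mu_h.\tag{S21}$$

Take $\vartheta=1$ first. Since $g\in L^1$, Eq. (S1) bounds the left side by a constant times $\rho_I$. This proves $\mu_h(Y)\lesssim\rho_I$ for $Y=\{|y|<y_0\}$.

Since $\mathcal S(y)-S\lesssim|y|^2$, we have $\mu_h(Y)\gtrsim p/W$, and hence $p=o(\rho_I)$. All additive errors in Eqs. (S17) and (S21) are therefore $o(\rho_I)$. Choose each neighborhood so that its relative errors are below $\varepsilon/4$, and insert Eq. (S21) with $\vartheta=\vartheta_i$ into Eq. (S17). This gives Eq. (9) and completes the proof of Proposition 2. ∎
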